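\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\dbar}{\bar\partial}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}

\title{A Weyl law in the chiral model of magic angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The chiral model of twisted bilayer graphene has a flat band for a discrete set of complex parameters, the magic angles. We show that for almost every smooth potential $U$ with all the symmetries of the model, these parameters are uniformly distributed in the plane with density $(2\pi^2)^{-1}\int|U(z)U(-z)|$, and that at least two thirds of them are degenerate. The regularity threshold is sharp. The law holds when the Fourier coefficients are randomized at any subexponential rate, and it fails for every nonzero real analytic potential. We also construct a nonzero real analytic potential with no magic angles at all.
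\end{abstract}

\maketitle

\section{Introduction and statement of results}

Two sheets of graphene with a small relative twist develop nearly flat bands at certain \emph{magic angles} \cite{BM}. In the chiral limit of Tarnopolsky--Kruchkov--Vishwanath \cite{TKV} these bands are exactly flat, and this article concerns the distribution of the angles at which that happens. The Hamiltonian is
\[
H(\alpha)=\begin{pmatrix}0&D(\alpha)^*\\ D(\alpha)&0\end{pmatrix},\quad
D(\alpha)=2D_{\bar z}+\alpha M_U,\quad
M_U=\begin{pmatrix}0&U(z)\\ U(-z)&0\end{pmatrix},
\]
where $D_{\bar z}=-i\partial_{\bar z}$ and $1/\alpha$ is proportional to the twisting angle. Let $\omega=e^{2\pi i/3}$ and $\Lambda=\frac43\pi i(\ZZ+\omega\ZZ)$, and let $\chi$ be the character of $\Lambda$ with $\chi(\frac43\pi i\omega^\ell)=\omega$ for all $\ell$. The potential is smooth and satisfies
\begin{equation}\label{eq:sym}
U(z+\gamma)=\overline{\chi(\gamma)}U(z),\ \ \gamma\in\Lambda,\qquad
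U(\omega z)=\omega U(z),\qquad U(\bar z)=\overline{U(z)}.
\end{equation}
We write $\mathscr P$ for the real vector space of such potentials, and $\mathscr P_\CC$ for its complexification, in which the last condition is dropped. The standard example is the Bistritzer--MacDonald potential $U_0(z)=\sum_{k=0}^2\omega^ke^{\frac12(z\bar\omega^k-\bar z\omega^k)}$.

Becker--Embree--Wittsten--Zworski \cite{BEWZ} reduced the problem of flat bands to the spectrum of one compact operator. Put
\[
\begin{gathered}
\mathscr H:=\{u\in L^2_{\rm loc}(\CC;\CC^2): u(z+\gamma)=\diag(\chi(\gamma),\overline{\chi(\gamma)})u(z),\ \gamma\in\Lambda\},\\
T:=(2D_{\bar z})^{-1}M_U:\mathscr H\to\mathscr H .
\end{gathered}
\]
Then $H(\alpha)$ has a flat band at zero energy if and only if $-1/\alpha$ is an eigenvalue of $T$. (Our $\mathscr H$ fixes one admissible Floquet parameter, and the spectrum does not depend on that choice.) We denote the set of these \emph{magic} $\alpha\in\CC$ by $\mathcal A$, the algebraic multiplicity of the eigenvalue by $m(\alpha)$, and put
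\[
N(R):=\sum_{\alpha\in\mathcal A,\ |\alpha|\le R}m(\alpha).
\]

The decay of the singular values of $T$ gives $N(R)=\mathcal O(R^2)$. Lower bounds are harder, since $T$ is far from normal. For $U_0$, a complex magic $\alpha$ was found in \cite{BEWZ} by computing $\tr T^4$, and a real one by Watson--Luskin \cite{WL}. Becker--Humbert--Zworski \cite{BHZ1} showed that the traces of the powers $T^{2\ell}$, $\ell\geq2$, lie in $\frac{\pi}{\sqrt3}\mathbb Q$, and deduced from the transcendence of $\pi$ that $\mathcal A$ is infinite. They obtained the same conclusion for generic trigonometric polynomials having at least one magic angle. Degenerate magic angles were studied in \cite{BHZ3}, and $\tr T^4$ was computed for further potentials by Zeng \cite{Ze}. These arguments give no rate of growth, and we know of no published asymptotic formula for $N(R)$. See \cite{Zw} for a survey.

The symbol of $T$ has eigenvalues $\pm V(z)^{1/2}/\xi$, $\xi\in\CC$, where $V(z):=U(z)U(-z)$. Counting volume in phase space therefore predicts
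\begin{equation}\label{eq:weyl}
N(R)=\frac{R^2}{2\pi}\int_{\CC/\Lambda}|V|\,dm+o(R^2),
\end{equation}
where $dm$ is Lebesgue measure. We prove that this is the typical behaviour, and we locate the regularity at which it stops being true.

Let $(W_j)_{j\ge1}$ be an orthonormal basis of $\mathscr P$, for the $L^2(\CC/\Lambda)$ norm, with $-\Delta W_j=\mu_j^2W_j$. Fix any $U_*\in\mathscr P$, and consider
\begin{equation}\label{eq:random}
U=U_*+\sum_j\sigma_jX_jW_j,\qquad e^{-w(\mu_j)}\le\sigma_j=\mathcal O(\mu_j^{-\infty}).
\end{equation}
Here $w$ is a nondecreasing function, and the $X_j$ are independent real random variables with uniformly bounded densities and $\sup_j\mathbb E|X_j|<\infty$. Almost surely $U\in\mathscr P$ and $V\not\equiv0$.

\begin{theo}\label{t:weyl}
Let $U$ be given by \eqref{eq:random}. If $w(r)=o(r)$, then \eqref{eq:weyl} holds almost surely.

More precisely, for any $w$ the following holds almost surely, with $C$ depending only on $\|U\|_{C^2}$. For all sufficiently large $R$ and all convex sets $Q\subset D(0,R)$,
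\begin{equation}\label{eq:local}
\Big|\sum_{\alpha\in\mathcal A\cap Q}m(\alpha)-\frac{|Q|}{2\pi^2}\int_{\CC/\Lambda}|V|\,dm\Big|\le Cs\,(s+\diam Q),
\qquad s:=\big(R\,w(CR)\big)^{1/2}.
\end{equation}
\end{theo}

For instance, $w(r)=r^\beta$ with $0<\beta<1$ corresponds to Gevrey perturbations. The error in \eqref{eq:weyl} is then $\mathcal O(R^{(3+\beta)/2})$, and the magic $\alpha$'s are equidistributed at all scales much larger than $R^{(1+\beta)/2}$.

The operator $T$ commutes with the rotation $\Omega u(z)=u(\omega z)$. Hence $m=m_0+m_1+m_2$, where $m_\ell$ is the multiplicity on $\mathscr H_\ell:=\ker(\Omega-\omega^\ell)$. We call $\alpha$ \emph{degenerate} if $\dim\ker_{\mathscr H}D(\alpha)\ge2$; this dimension is the multiplicity of the flat band \cite{BHZ3}.

\begin{theo}\label{t:deg}
In the setting of Theorem \ref{t:weyl}, the estimate \eqref{eq:local} holds for each $m_\ell$, with $6\pi^2$ in place of $2\pi^2$. If $w(r)=o(r)$, then almost surely the degenerate magic $\alpha$'s contribute at least $(\frac23-o(1))N(R)$ to $N(R)$.
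\end{theo}

The next result is deterministic. The constant in \eqref{eq:weyl} is always an upper bound on average, and analytic potentials never attain it.

\begin{theo}\label{t:anal}
For every $U\in\mathscr P$,
\begin{equation}\label{eq:upper}
\int_0^R\frac{N(r)}r\,dr\le\frac{R^2}{4\pi}\int_{\CC/\Lambda}|V|\,dm+\mathcal O(R).
\end{equation}
If $U\not\equiv0$ is real analytic, then
\begin{equation}\label{eq:strict}
\limsup_{R\to\infty}\frac1{R^2}\int_0^R\frac{N(r)}r\,dr<\frac1{4\pi}\int_{\CC/\Lambda}|V|\,dm,
\end{equation}
so that \eqref{eq:weyl} is false.
\end{theo}

Thus, if $U_*=U_0$, $\sigma_j=e^{-w(\mu_j)}$ and $w(r)/r$ has a limit in $[0,\infty]$, then the Weyl law holds almost surely exactly when that limit is $0$. In the analytic class the failure can be complete. In particular, the symmetries \eqref{eq:sym} do not force magic angles to exist.

\begin{theo}\label{t:none}
There is a real analytic $U\in\mathscr P$, $U\not\equiv0$, for which $\mathcal A=\emptyset$.
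\end{theo}

The proofs have two main steps. In \S\ref{s:det} we identify the logarithm of the Fredholm determinant of $T$ with the minimum of a convex functional. This reduces the Weyl law to a bound $e^{o(|\alpha|)}$ on the normalized zero modes of $D(\alpha)$. In \S\ref{s:ran} we show that the squares of these zero modes can be read off from the logarithmic derivatives, with respect to $U$, of four entire functions. Logarithmic derivatives of entire functions are rarely large, and this gives the bound.

The link between determinants of $\dbar$-operators and Donaldson's functional goes back to Quillen \cite{Qu} and Donaldson \cite{Do1,Do2}, and in physics to Polyakov--Wiegmann \cite{PW}. Holomorphic vector bundles were used to describe magic angles by Iugov--Nekrasov \cite{IN} and Dyatlov--Zeng--Zworski \cite{DZZ}. Counting zeros by comparison with a subharmonic majorant is the method of Hager \cite{Ha} and Sj\"ostrand \cite{Sj}, and an almost sure Weyl law for elliptic operators is due to Bordeaux Montrieux--Sj\"ostrand \cite{BMS}. The closest result for the chiral model is that of Becker--Oltman--Vogel \cite{BOV}. They prove a probabilistic Weyl law for the eigenvalues of $D(\alpha)$, at a fixed large $\alpha$, under perturbations which break \eqref{eq:sym} and destroy the flat bands. Here all symmetries are kept, and it is the flat bands that are counted. The proof of \eqref{eq:strict} uses a complex deformation in the spirit of Melin--Sj\"ostrand \cite{MS}.

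\medskip\noindent
{\bf Remark.} We do not determine the asymptotics of $N(R)$ for $U_0$ itself. Theorem \ref{t:anal} only shows that they differ from \eqref{eq:weyl}. By Theorem \ref{t:weyl}, arbitrarily small Gevrey perturbations of $U_0$ restore \eqref{eq:weyl}.

\section{Preliminaries}

We write $\partial=\partial_z$ and $\dbar=\partial_{\bar z}$. For a $3\Lambda$-periodic function we put $\int f:=\frac19\int_{\CC/3\Lambda}f\,dm$. When $f$ is $\Lambda$-periodic this is its integral over $\CC/\Lambda$. We say that $f$ has character $\chi$ if $f(z+\gamma)=\chi(\gamma)f(z)$ for $\gamma\in\Lambda$. Note that $\chi(\omega\gamma)=\chi(\gamma)$ and $\chi(\bar\gamma)=\overline{\chi(\gamma)}$.

\subsection{An elliptic kernel}
Since $\chi\ne1$, the operator $\dbar$ is invertible on functions with character $\chi$. Hence there is a unique meromorphic $F$ with character $\chi$, poles only on $\Lambda$, and $F(z)=1/z+\mathcal O(1)$ near $0$. Uniqueness gives $F(\omega z)=\bar\omega F(z)$ and $F(\bar z)=\overline{F(z)}$. It follows that
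\begin{equation}\label{eq:F}
F(z)=1/z+\mathcal O(z^2),\qquad F(z)F(-z)=-\wp(z),
\end{equation}
where $\wp$ is the Weierstrass function of $\Lambda$. The inverse of $2D_{\bar z}$ on $\mathscr H$ has kernel $K(z-z')$, where
\begin{equation}\label{eq:K}
K(z)=\frac i{2\pi}\diag\big(F(z),-F(-z)\big).
\end{equation}

The fixed points of $z\mapsto\omega z$ on $\CC/\Lambda$ are $0$ and $\pm z_S$, where $z_S=4\pi/(3\sqrt3)$, and $\chi((\omega-1)z_S)\ne1$. Since $\wp(\omega z)=\omega\wp(z)$, the zeros of $\wp$ are $\pm z_S$, and they are simple. So all zeros and poles of $F(\pm z)$ are simple and lie at the fixed points.

If $\Phi$ is meromorphic with simple poles, $p$ is smooth and $\Phi p$ is $\Lambda$-periodic, then Stokes' theorem gives
\begin{equation}\label{eq:res}
\int\Phi\,\dbar p=-\pi\sum_{z\in\CC/\Lambda}\Res(\Phi,z)\,p(z).
\end{equation}

\subsection{Protected states}
We need the protected zero modes of \cite{TKV,BEWZ} as entire functions of the potential, with a growth bound. Let $\mathscr X_\ell$ be the space of $u\in L^2_{\rm loc}(\CC;\CC^2)$ such that $u_1$ is $\Lambda$-periodic, $u_2$ has character $\chi$, and $\Omega u=\omega^\ell u$.

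\begin{lemm}\label{l:u}
There is an entire map $\mathscr P_\CC\ni U\mapsto u=u(U)\in\mathscr X_0\cap C^\infty$ which equals $e_1=(1,0)^t$ at $U=0$ and satisfies
\[
(2D_{\bar z}+M_U)u=0,\qquad \|u\|_\infty\le\exp C(1+\|U\|_\infty^3).
\]
\end{lemm}

\begin{proof}
Both $2D_{\bar z}$ and $M_U$ map $\mathscr X_0\cap H^1_{\rm loc}$ to $\mathscr X_1$. The space $\mathscr X_1$ is orthogonal to the constants, so Fourier series give a right inverse $P:\mathscr X_1\to\mathscr X_0$ of $2D_{\bar z}$. The operator $B=PM_U$ lies in the Schatten class $\mathcal S_3$, with $\|B\|_3\le C\|U\|_\infty$. Put
\[
u:={\det}_3(1+B)\,(1+B)^{-1}e_1 .
\]
The operator ${\det}_3(1+B)(1+B)^{-1}$ is entire in $B$, and its norm is at most $\exp C(1+\|B\|_3^3)$ \cite[\S XI.9]{DS}. Applying $2D_{\bar z}$ to $(1+B)u={\det}_3(1+B)e_1$ gives the equation. Elliptic regularity gives smoothness and $\|u\|_\infty\le C(1+\|U\|_\infty)^2\|u\|_{L^2}$.
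\end{proof}

The function $u'(z):=(-u_2(-z),u_1(-z))^t$ solves the same equation. The Wronskian $v=v(U):=\det(u,u')$ is holomorphic and periodic in $z$, hence constant. Rotation invariance forces $u_2(\pm z_S)=0$. Evaluating the Wronskian at $z_S$, as in \cite{TKV}, and at $0$, we find
\begin{equation}\label{eq:fh}
v=f_+f_-=h_+h_-,\qquad f_\pm:=u_1(\pm z_S),\qquad h_\pm:=u_1(0)\pm iu_2(0).
\end{equation}
The four functions $\varphi\in\{f_\pm,h_\pm\}$ are entire on $\mathscr P_\CC$, and
\begin{equation}\label{eq:growth}
\varphi(0)=1,\qquad \log|\varphi(U)|\le C(1+\|U\|_\infty^3).
\end{equation}

When $v\ne0$ we define the $SL_2(\CC)$-valued function
\[
\Psi=\Psi(U):=v^{-1/2}(u,u').
\]
The choice of square root will not matter. Multiplication by $\Psi$ preserves $\mathscr H$, and
\begin{equation}\label{eq:conj}
2D_{\bar z}+M_U=\Psi\,2D_{\bar z}\,\Psi^{-1},\qquad \Psi(\omega z)=\Psi(z),\qquad
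\Psi_{11}(\pm z_S)^2=f_\pm/f_\mp .
\end{equation}
For fixed $U$, the function $\alpha\mapsto v(\alpha U)$ vanishes only on a discrete set, which contains $\mathcal A$.

The following identities are the source of the probabilistic estimate. We write $\partial_W$ for the derivative with respect to the potential in the direction $W\in\mathscr P_\CC$.

\begin{lemm}\label{l:var}
Suppose that $v(U)\ne0$, let $r=(r_1,r_2)$ be the second row of $\Psi(U)$, and put
\[
E_1:=r_1r_2/\wp,\qquad E_2:=F(-z)r_1^2-F(z)r_2^2 .
\]
There are absolute constants $c_1,c_2\ne0$ such that, for all $W\in\mathscr P_\CC$,
\[
\partial_W\log(f_+/f_-)=c_1\int WE_1,\qquad \partial_W\log(h_+/h_-)=c_2\int WE_2 .
\]
\end{lemm}

\begin{proof}
Write $\partial_Wu=pu+qu'$. Then $p$ is $\Lambda$-periodic and $q$ has character $\chi$. Differentiating the equation gives $(2D_{\bar z}p)u+(2D_{\bar z}q)u'=-M_Wu$, that is,
\begin{equation}\label{eq:pq}
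\begin{split}
2i\dbar p&=(\Psi^{-1}M_W\Psi)_{11}=v^{-1}\big(W(z)u_2u_2'-W(-z)u_1u_1'\big),\\
2i\dbar q&=v^{-1}\big(W(-z)u_1^2-W(z)u_2^2\big).
\end{split}
\end{equation}
Since $u_1'(\pm z_S)=0$ and $u'(0)=(-u_2(0),u_1(0))^t$, we have
\begin{equation}\label{eq:pq2}
\partial_W\log f_\pm=p(\pm z_S),\qquad \partial_W\log h_\pm=p(0)\pm iq(0).
\end{equation}
By \eqref{eq:res}, $p(z_S)-p(-z_S)$ is a nonzero multiple of $\int\wp^{-1}\dbar p$, and $q(0)$ is a nonzero multiple of $\int F(-z)\dbar q$. Insert \eqref{eq:pq} and substitute $z\mapsto-z$ in the terms containing $W(-z)$. The formulas follow, since $u_1(-z)=u_2'(z)$ and $u_1'(-z)=-u_2(z)$.
\end{proof}

\section{Determinant computations}\label{s:det}

Fix $U\in\mathscr P$. Since $T\in\mathcal S_3$, we can define the entire functions
\[
d_\ell(\alpha):={\det}_3(1+\alpha T|_{\mathscr H_\ell}),\qquad d:=d_0d_1d_2 .
\]
They vanish at $\alpha$ to orders $m_\ell(\alpha)$ and $m(\alpha)$, and $\log|d_\ell(\alpha)|\le C|\alpha|^3$. In this section $\Psi$ and $f_\pm$ are evaluated at $\alpha U$, and
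\[
J:=(\partial\Psi)\Psi^{-1}.
\]

\subsection{Trace formulas}
The splitting of traces according to rotations was used in \cite{BHZ3}. We need it for the resolvent.

\begin{prop}\label{p:trace}
There are constants $c,c_\ell'\in\CC$, depending on $U$, such that whenever $v(\alpha U)\ne0$,
\begin{align}
\partial_\alpha\log d&=\frac i{2\pi}\int\tr(JM_U)+c\alpha,\label{eq:dd}\\
\partial_\alpha\log d_\ell&=\tfrac13\partial_\alpha\log d+\kappa_\ell\,\partial_\alpha\log(f_+/f_-)+c_\ell'\alpha,\label{eq:dl}
\end{align}
where $(\kappa_0,\kappa_1,\kappa_2)=\pm(\frac13,-\frac23,\frac13)$. In particular, $m_0=m_2$.
\end{prop}

\begin{proof}
We have $\partial_\alpha\log d_\ell=\frac13\sum_{k=0}^2\omega^{-k\ell}\tr(\Omega^kB_\alpha)$, where
\[
B_\alpha:=\alpha^2(1+\alpha T)^{-1}T^3=D(\alpha)^{-1}M_U-T+\alpha T^2
\]
is of trace class. Let $I_\delta$ be convolution with a smooth, compactly supported, radial approximate identity. Then $\tr(\Omega^kB_\alpha)=\lim_{\delta\to0}\tr(\Omega^kI_\delta B_\alpha)$, and for $\delta>0$ the three terms can be treated separately. The term $T$ is off-diagonal and contributes zero. We show below that the first term has a limit. The third term then has a limit too, and that limit is linear in $\alpha$.

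By \eqref{eq:conj}, the kernel of $D(\alpha)^{-1}M_U$ is
\[
\Psi(z)K(z-z')\Psi(z')^{-1}M_U(z').
\]
Let $k=0$. By \eqref{eq:F}, \eqref{eq:K} and $\tr M_U=0$, the matrix trace of this kernel is
\[
\frac i{2\pi}\tr(JM_U)(z')+\frac{\bar z-\bar z'}{z-z'}\,e(z')+\mathcal O(|z-z'|)
\]
with $e$ smooth. Radial averaging removes the second term, and \eqref{eq:dd} follows.

Let $k=1,2$. Since $K$ is locally integrable and $\Psi(\omega z)=\Psi(z)$, the limit is
\[
\int\tr\big(K((\omega^k-1)z)\Psi^{-1}M_U\Psi\big)=\int\Phi_k\,(\Psi^{-1}M_U\Psi)_{11},
\]
where $\Phi_k(z)=\frac i{2\pi}(F(y)+F(-y))$ with $y=(\omega^k-1)z$. The function $\Phi_k$ is even and $\Lambda$-periodic, and its only poles are $\pm z_S$. Its residue at $z_S$ is $i\theta_k/2\pi$, where
\[
\theta_k=\frac{\chi(\gamma_k)-\overline{\chi(\gamma_k)}}{\omega^k-1},\qquad \gamma_k=(\omega^k-1)z_S .
\]
Thus $\theta_1=\pm e^{-i\pi/3}$ and $\theta_2=\bar\theta_1$. By \eqref{eq:pq} with $W=U$, together with \eqref{eq:res} and \eqref{eq:pq2}, the limit equals $\theta_k\,\partial_\alpha\log(f_+/f_-)$. This proves \eqref{eq:dl} with $\kappa_\ell=\frac23\Re(\omega^{-\ell}\theta_1)$.

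Finally, $\kappa_0=\kappa_2$ shows that $d_0/d_2$ has neither zeros nor poles.
\end{proof}

\subsection{Donaldson's functional}
Let $A$ be a smooth traceless $2\times2$ matrix function on $\CC/3\Lambda$. For $g\in C^\infty(\CC/3\Lambda;SL_2(\CC))$ put
\[
A^g:=gAg^{-1}-(\dbar g)g^{-1},\qquad \Theta(A):=\partial A+\dbar A^*+[A,A^*].
\]
Then $g(\dbar+A)g^{-1}=\dbar+A^g$, and $\Theta(A)$ is the curvature of the unitary connection with $(0,1)$ part $\dbar+A$. We write $|A|$ for the Hilbert--Schmidt norm.

We use the following result of Donaldson \cite[\S1]{Do1}. There is a real functional $\mathcal S_A(g)$, depending only on $g^*g$, such that for traceless Hermitian matrix functions $s$,
\begin{equation}\label{eq:don}
\frac d{d\tau}\mathcal S_A(e^{\tau s}g)=2\int\tr\big(s\,\Theta(A^{e^{\tau s}g})\big).
\end{equation}
We normalize it by $\mathcal S_A(I)=\int|A|^2$. Differentiating again and integrating by parts gives
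\begin{equation}\label{eq:convex}
\frac{d^2}{d\tau^2}\mathcal S_A(e^{\tau s}g)=4\int\big|\dbar s+[A^{e^{\tau s}g},s]\big|^2\ge0 .
\end{equation}

A \emph{frame} for $A$ is a map $\Psi\in C^\infty(\CC/3\Lambda;SL_2(\CC))$ with $\dbar\Psi+A\Psi=0$. In that case $A^{\Psi^{-1}}=0$, so \eqref{eq:don} and \eqref{eq:convex} show that
\[
S(A):=\min_g\mathcal S_A(g)=\mathcal S_A(\Psi^{-1}).
\]

\begin{lemm}\label{l:dS}
If $A_t$ is a smooth family with a smooth family of frames $\Psi_t$, then
\[
\frac d{dt}S(A_t)=2\Re\int\tr\big((\partial\Psi_t)\Psi_t^{-1}\,\partial_tA_t\big).
\]
\end{lemm}

\begin{proof}
We claim that
\begin{equation}\label{eq:Adep}
\mathcal S_A(g)-\int|A^g|^2+2\Re\int\tr(g^{-1}(\partial g)A)
\end{equation}
does not depend on $A$. It vanishes at $g=I$, and every $g$ can be joined to $I$, because $SL_2(\CC)$ is $2$-connected. Consider a variation $\dot g=Xg$, and put $s=\frac12(X+X^*)$ and $B=A^g$. Then $\dot B=-\dbar X-[B,X]$. The derivatives of the three terms in \eqref{eq:Adep} are
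\[
\begin{gathered}
4\Re\int\tr(s\,\partial B)+2\int\tr(s[B,B^*]),\\
-2\Re\int\tr(X^*\partial B)-2\int\tr(s[B,B^*]),\\
-2\Re\int\tr\big(X\,\partial(B+(\dbar g)g^{-1})\big).
\end{gathered}
\]
Their sum does not involve $A$, which proves the claim.

Since $\Psi_t^{-1}$ is a critical point, we may differentiate $\mathcal S_{A_t}(g)$ with $g=\Psi_t^{-1}$ held fixed. There $A_t^g=0$ and $g^{-1}\partial g=-(\partial\Psi_t)\Psi_t^{-1}$, so \eqref{eq:Adep} gives the formula.
\end{proof}

\begin{lemm}\label{l:two}
Let $A=\frac{i\alpha}2\left(\begin{smallmatrix}0&b_1\\ b_2&0\end{smallmatrix}\right)$, with $b_1,b_2$ smooth and $|\alpha|\ge2$, and suppose that $A$ has a frame $\Psi$. Then
\[
-C|\alpha|\log(|\alpha|\,\|\Psi\|_\infty)\le S(A)-\frac{|\alpha|^2}2\int|b_1b_2|\le C|\alpha|,
\]
where $C$ depends only on the $C^2$ norms of $b_1$ and $b_2$.
\end{lemm}

\begin{proof}
Put $\varepsilon=1/|\alpha|$ and $\langle b\rangle=(|b|^2+\varepsilon^2)^{1/2}$. We first show that, for $b=b_1,b_2$,
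\begin{equation}\label{eq:gl}
\int\frac{|\nabla b|^2}{\langle b\rangle^2}\le\frac C\varepsilon,\qquad \int\frac{|\nabla b|}{\langle b\rangle^{1/2}}\le C .
\end{equation}
Treating real and imaginary parts separately, we may assume that $b$ is real. The first integral equals $-\varepsilon^{-1}\int\Delta b\,\arctan(b/\varepsilon)$. For the second, restrict $b$ to a closed line in one of two lattice directions. The set $\{b'\ne0\}$ is a union of intervals $I$, at whose endpoints $b'=0$. On $I$ the function $b$ is monotone, with oscillation at most $\|b''\|_\infty|I|^2$. Hence $\int_I|b'||b|^{-1/2}\le C|I|$. Summing over $I$ and integrating over the lines proves \eqref{eq:gl}.

We take as a test function
\[
g_0=\diag(e^\phi,e^{-\phi}),\qquad e^{4\phi}=\langle b_2\rangle/\langle b_1\rangle .
\]
Since $|b|^2/\langle b\rangle$ and $\langle b\rangle$ are both $|b|+\mathcal O(\varepsilon)$, we have
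\begin{equation}\label{eq:bal}
e^{4\phi}|b_1|^2=|b_1b_2|+\mathcal O(\varepsilon),\qquad e^{-4\phi}|b_2|^2=|b_1b_2|+\mathcal O(\varepsilon).
\end{equation}
By \eqref{eq:gl}, $\int(|\nabla\phi|^2+|\Delta\phi|)\le C|\alpha|$. The diagonal entries of $\Theta(A^{g_0})$ are
\[
\pm\Big(-\tfrac12\Delta\phi+\tfrac14|\alpha|^2\big(e^{4\phi}|b_1|^2-e^{-4\phi}|b_2|^2\big)\Big).
\]
The same formula holds with $\tau\phi$ in place of $\phi$, so integrating \eqref{eq:don} from $\tau=0$ to $1$ gives
\[
\mathcal S_A(g_0)=\int\Big(|\nabla\phi|^2+\tfrac14|\alpha|^2\big(e^{4\phi}|b_1|^2+e^{-4\phi}|b_2|^2\big)\Big)
=\frac{|\alpha|^2}2\int|b_1b_2|+\mathcal O(|\alpha|).
\]
This proves the upper bound.

The off-diagonal entries of $\Theta(A^{g_0})$ are bounded by
\[
C|\alpha|\Big(e^{2\phi}\big(|\nabla b_1|+|b_1||\nabla\phi|\big)+e^{-2\phi}\big(|\nabla b_2|+|b_2||\nabla\phi|\big)\Big)
\le C|\alpha|\sum_{k=1}^2\frac{|\nabla b_k|}{\langle b_k\rangle^{1/2}} .
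\]
With \eqref{eq:gl} and \eqref{eq:bal}, this gives $\int|\Theta(A^{g_0})|\le C|\alpha|$. Write $g_0\Psi=e^{-s}k$, with $s$ Hermitian and $k$ unitary. Then $e^sg_0=k\Psi^{-1}$ is a minimizer, and $|s|\le C\log(|\alpha|\|\Psi\|_\infty)$. By \eqref{eq:don} and \eqref{eq:convex},
\[
S(A)=\mathcal S_A(e^sg_0)\ge\mathcal S_A(g_0)+2\int\tr\big(s\,\Theta(A^{g_0})\big),
\]
and the lower bound follows.
\end{proof}

We summarize this section in the following theorem.

\begin{theo}\label{t:det}
Let $U\in\mathscr P$ and $\mathcal D(\alpha):=e^{-c\alpha^2/2}d(\alpha)$, with $c$ as in \eqref{eq:dd}. If $v(\alpha U)\ne0$, then
\begin{equation}\label{eq:DS}
2\pi\log|\mathcal D(\alpha)|=S\big(\tfrac{i\alpha}2M_U\big).
\end{equation}
If in addition $|\alpha|\ge2$, then
\begin{equation}\label{eq:two}
-C|\alpha|\log\big(|\alpha|\,\|\Psi(\alpha U)\|_\infty\big)\le\log|\mathcal D(\alpha)|-\frac{|\alpha|^2}{4\pi}\int|V|\le C|\alpha|,
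\end{equation}
where $C$ depends only on $\|U\|_{C^2}$. The upper bound holds for all $|\alpha|\ge2$.
\end{theo}

\begin{proof}
We have $D(\alpha)=-2i(\dbar+\frac{i\alpha}2M_U)$, so $\Psi(\alpha U)$ is a frame. By Lemma \ref{l:dS} and \eqref{eq:dd}, both sides of \eqref{eq:DS} are real functions with $\partial_\alpha$ derivative $\frac i2\int\tr(JM_U)$. They vanish at $\alpha=0$, and the set $\{\alpha:v(\alpha U)\ne0\}$ is connected. This proves \eqref{eq:DS}. Lemma \ref{l:two} gives \eqref{eq:two}, and the upper bound extends to all $|\alpha|\geq2$ by continuity.
\end{proof}

\section{Random potentials and the Weyl law}\label{s:ran}

In view of Theorem \ref{t:det}, we have to bound $\Psi(\alpha U)$ for most $\alpha$. We write $\partial_j=\partial_{W_j}$. The $W_j$ also form an orthonormal basis of $\mathscr P_\CC$, and $\#\{j:\mu_j\le R\}=\mathcal O(R^2)$.

\subsection{A deterministic bound}
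The next proposition shows that if $\Psi$ is large, then a logarithmic derivative is large in a direction of frequency $\mathcal O(R)$. It is the linear cutoff which makes the threshold in Theorem \ref{t:weyl} sharp.

\begin{prop}\label{p:frame}
Let $U\in\mathscr P$ and $C_0=3(\|U\|_\infty+1)$. For $R$ sufficiently large, $|\alpha|\le R$ and $v(\alpha U)\ne0$,
\[
\|\Psi(\alpha U)\|_\infty^2\le R^{15}\max_{\mu_j\le C_0R}\ \max_{\varphi\in\{f_\pm,h_\pm\}}|(\partial_j\log\varphi)(\alpha U)| .
\]
\end{prop}

\begin{proof}
Let $n=\|\Psi\|_\infty$, and let $\lambda$ be the double maximum on the right. Constants in this proof may depend on $U$. We use two standard consequences of the equation $(2D_{\bar z}+\alpha M_U)\Psi=0$.

First, interior elliptic estimates on discs of radius $1/R$ give $\|\nabla\Psi\|_\infty\le CRn$. Second, with semiclassical parameter $1/R$ the symbol $\xi+(\alpha/R)M_U(z)$ is invertible for $|\xi|>\|U\|_\infty$. By the semiclassical elliptic estimate \cite[Theorem E.33]{DZ}, the Fourier modes of $\Psi$ of frequency greater than $C_0R/3$ add up to $\mathcal O(R^{-\infty})n$ in every $C^k$ norm.

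Let $E_1,E_2$ be as in Lemma \ref{l:var}, at the potential $\alpha U$, and put
\[
\rho:=\big(1+|\wp|^{-2}+|F(z)|^2+|F(-z)|^2\big)^{-1}.
\]
The products of $\rho$ with the complex conjugates of $1/\wp$, $F(z)$ and $F(-z)$ are smooth. Each $E_i$ has character $\chi$ and satisfies $E_i(\omega z)=\bar\omega E_i(z)$. Therefore
\[
W:=\rho\bar E_i\in\mathscr P_\CC .
\]
This $W$ is a quadratic expression in $\bar\Psi$ with fixed smooth coefficients. Hence $\|W\|_\infty\le Cn^2$, and
\[
W=\sum_{\mu_j\le C_0R}\langle W,W_j\rangle W_j+\mathcal O_{L^\infty}(R^{-\infty})n^2 .
\]
We also have $\int|E_i|\le Cn^2$. Lemma \ref{l:var} gives $|\int W_jE_i|\le C\lambda$ for $\mu_j\le C_0R$, and so
\begin{equation}\label{eq:Eup}
\int\rho|E_i|^2=\int WE_i\le CR^2n^2\lambda+\mathcal O(R^{-\infty})n^4,\qquad i=1,2 .
\end{equation}

We now bound these integrals from below. Put $x=F(-z)r_1^2$ and $y=F(z)r_2^2$. Then $x-y=E_2$, and $xy=-\wp^3E_1^2$ by \eqref{eq:F}. Thus
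\[
|x|^2+|y|^2\le|E_2|^2+2|\wp|^3|E_1|^2 .
\]
The first row of $\Psi$ at $z$ has the same norm as the second row at $-z$. By the gradient bound, $|r|\ge n/C$ on some disc of radius $1/(CR)$. On at least half of that disc, the distance to the three fixed points is at least $1/(C'R)$. There
\[
|F(\pm z)|\ge\frac1{CR},\qquad |\wp|\le CR^2,\qquad \rho\ge\frac1{CR^2}.
\]
It follows that $\int\rho(|E_1|^2+|E_2|^2)\ge R^{-12}n^4/C$. For large $R$ this absorbs the error in \eqref{eq:Eup}, and we obtain $n^2\le CR^{14}\lambda$.
\end{proof}

\subsection{Logarithmic derivatives}
From now on $U$ is the random potential \eqref{eq:random}.

\begin{lemm}\label{l:prob}
Almost surely, for all sufficiently large $R\in2^{\mathbb N}$ there is a set $\mathcal B_R\subset D(0,R)$ of area at most $R^{-2}$ with the following property. For $\alpha\in D(0,R)\setminus\mathcal B_R$ we have $v(\alpha U)\ne0$ and
\[
|(\partial_j\log\varphi)(\alpha U)|\le R^{67}/\sigma_j,\qquad \mu_j\le R^2,\quad\varphi\in\{f_\pm,h_\pm\}.
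\]
\end{lemm}

\begin{proof}
It suffices to treat one $\varphi$, with the area bound $R^{-2}/4$. Let $\mathcal E_R$ be the event that $\|U\|_\infty\le R^6$ and $|X_j|\le R^6$ for all $j$ with $\mu_j\le R^2$. We have $\mathbb E\|U\|_\infty<\infty$, and there are $\mathcal O(R^4)$ such $j$. By Markov's inequality, $\mathbb P(\mathcal E_R^c)=\mathcal O(R^{-2})$.

On $\mathcal E_R$, \eqref{eq:growth} shows that the subharmonic function $\alpha\mapsto\log|\varphi(\alpha U)|$ vanishes at $0$ and is at most $CR^{21}$ on $D(0,R)$. Its $L^1$ norm on that disc is therefore $\mathcal O(R^{23})$. Hence
\begin{equation}\label{eq:apriori}
\log|\varphi(\alpha U)|\ge-R^{27}
\end{equation}
outside a set of $\alpha$'s of area $\mathcal O(R^{-4})$.

Now fix $\alpha\in D(0,R)$, an index $j$ with $\mu_j\le R^2$, and all $X_i$ with $i\ne j$. Let $e(t)$ be the entire function obtained from $\varphi(\alpha U)$ by setting $X_j=t$. Call $t\in\RR$ admissible if $\mathcal E_R$ and \eqref{eq:apriori} hold for $X_j=t$. Suppose that some $t_0$ is admissible. Since $\sigma_j\|W_j\|_\infty\le C$, we have $\log|e(t)|\le CR^{21}$ for complex $t$ with $|t-t_0|\le8R^6$. By Jensen's formula, $e$ has $\mathcal O(R^{27})$ zeros $t_k$ with $|t_k-t_0|\le4R^6$. By Landau's lemma \cite[\S3.9]{Ti},
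\[
\frac{e'(t)}{e(t)}=\sum_k\frac1{t-t_k}+\mathcal O(R^{27}),\qquad |t-t_0|\le2R^6 .
\]
This range contains every admissible $t$. So $|e'/e|\le CR^{64}$ at all admissible points at distance at least $R^{-37}$ from the $t_k$. The remaining admissible points form a set of measure $\mathcal O(R^{-10})$. As $X_j$ is independent of the other variables and has bounded density,
\[
\mathbb P\Big(\mathcal E_R\text{ and \eqref{eq:apriori} hold, and }|\alpha\sigma_j(\partial_j\log\varphi)(\alpha U)|>CR^{64}\Big)=\mathcal O(R^{-10}).
\]

Sum over $j$ and integrate over $\alpha\in D(0,R)$. Let $\mathcal B_R$ consist of the disc $D(0,R^{-2})$, the $\alpha$'s violating \eqref{eq:apriori}, and the $\alpha$'s in the event above for some $j$. We obtain $\mathbb E(\mathbf 1_{\mathcal E_R}|\mathcal B_R|)=\mathcal O(R^{-4})$, and therefore $\mathbb P(|\mathcal B_R|>R^{-2}/4)=\mathcal O(R^{-2})$. The Borel--Cantelli lemma completes the proof. That $v(\alpha U)\ne0$ follows from \eqref{eq:fh} and \eqref{eq:apriori}.
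\end{proof}

\subsection{Counting zeros}

\begin{proof}[Proof of Theorems \ref{t:weyl} and \ref{t:deg}]
Fix a sample for which $U\in\mathscr P$ and Lemma \ref{l:prob} holds, and let $R\in2^{\mathbb N}$ be large. Constants $C$ depend only on $\|U\|_{C^2}$. The rapid decay of $\sigma_j$ implies that $w(r)/\log r\to\infty$. Proposition \ref{p:frame} and Lemma \ref{l:prob} then give
\begin{equation}\label{eq:Psib}
\log\big(R\,\|\Psi(\alpha U)\|_\infty\big)\le w(C_0R),\qquad \alpha\in D(0,R)\setminus\mathcal B_R .
\end{equation}

By \eqref{eq:dl}, the function
\[
y_\ell(\alpha):=\tfrac13\log|\mathcal D(\alpha)|+\kappa_\ell\log|(f_+/f_-)(\alpha U)|-\frac{|\alpha|^2}{12\pi}\int|V|
\]
differs from $\log|d_\ell(\alpha)|-\frac{|\alpha|^2}{12\pi}\int|V|$ by a harmonic quadratic polynomial. Hence $y_\ell\le\mathcal O(1+|\alpha|^3)$, and
\begin{equation}\label{eq:riesz}
\frac1{2\pi}\Delta y_\ell=\sum_{\alpha\in\mathcal A}m_\ell(\alpha)\delta_\alpha-\frac1{6\pi^2}\int|V| .
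\end{equation}
By \eqref{eq:conj}, $\big|\log|f_+/f_-|\big|\le2\log\|\Psi\|_\infty$. Combining this with \eqref{eq:two} and \eqref{eq:Psib}, we find
\begin{equation}\label{eq:good}
|y_\ell(\alpha)|\le\eta:=CR\,w(C_0R)\qquad\text{for }2\le|\alpha|<R,\ \alpha\notin\mathcal B_R .
\end{equation}

We upgrade this to an $L^1$ bound. Since $\Delta y_\ell\ge-C$, the value of $y_\ell$ at the centre of a disc of radius at most $5$ is bounded by its mean over the disc plus $C$. On a unit disc, the set $\mathcal B_R\cup D(0,2)$ contributes at most $\mathcal O(R^3R^{-2})$ to that mean, and this is $o(\eta)$. Hence $y_\ell\le2\eta$ on $D(0,R-1)$.

Let $|\alpha_0|\le R-10$. The disc $D(\alpha_0,4)$ contains a point $\alpha_1$ at which \eqref{eq:good} holds. The mean of the nonnegative function $2\eta-y_\ell$ over $D(\alpha_1,5)$ is then at most $3\eta+C$. Therefore
\begin{equation}\label{eq:L1}
\int_{D(\alpha_0,1)}|y_\ell|\,dm\le C\eta,\qquad |\alpha_0|\le R-10 .
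\end{equation}

Let $Q\subset D(0,R/4)$ be convex, and let $1\le s\le R/4$. Choose smooth functions $0\le\psi_-\le\mathbf 1_Q\le\psi_+\le1$ which agree with $\mathbf 1_Q$ outside the $s$-neighbourhood of $\partial Q$ and satisfy $|\Delta\psi_\pm|\le Cs^{-2}$. That neighbourhood is covered by $Cs(s+\diam Q)$ unit discs. Testing \eqref{eq:riesz} against $\psi_\pm$ and using \eqref{eq:L1}, we obtain
\[
\Big|\sum_{\alpha\in\mathcal A\cap Q}m_\ell(\alpha)-\frac{|Q|}{6\pi^2}\int|V|\Big|\le Cs(s+\diam Q)\Big(1+\frac\eta{s^2}\Big).
\]

For a general large radius $R'$, take $R\in2^{\mathbb N}\cap[4R',8R')$ and $s^2=R'w(CR')$ with $C\ge8C_0$. Then $\eta\le Cs^2$. If $s\le R'$, we get \eqref{eq:local} for each $m_\ell$. If $s>R'$, the estimate follows from $N(R')\le CR'^2$, which is a consequence of Jensen's formula and the upper bound in \eqref{eq:two}. Summing over $\ell$ proves \eqref{eq:local}. When $w(r)=o(r)$ we have $s=o(R')$, and \eqref{eq:weyl} follows.

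Finally, $m_0=m_2$ by Proposition \ref{p:trace}. If $m_0(\alpha)>0$, then $D(\alpha)$ has a nonzero kernel in both $\mathscr H_0$ and $\mathscr H_2$, so $\alpha$ is degenerate. Such $\alpha$'s contribute at least $\sum_{|\alpha|\le R}(m_0+m_2)(\alpha)=(\frac23+o(1))N(R)$.
\end{proof}

\section{Analytic potentials}

\subsection{Failure of the Weyl law}

\begin{proof}[Proof of Theorem \ref{t:anal}]
Jensen's formula reads
\begin{equation}\label{eq:jensen}
\int_0^R\frac{N(r)}r\,dr=\frac1{2\pi}\int_0^{2\pi}\log|\mathcal D(Re^{i\theta})|\,d\theta,
\end{equation}
so \eqref{eq:upper} follows from Theorem \ref{t:det}.

Let $U\not\equiv0$ be real analytic. Then $V\not\equiv0$. Also $\partial V\not\equiv0$, since otherwise the periodic function $V$ would be constant, while $V(0)=0$. Choose a small disc $\mathcal O$ on which $V$ and $\partial V$ do not vanish, and write $V=\lambda^2$ there. For all but at most two $\theta\in[0,2\pi)$, the function
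\[
\zeta:=\lambda\big(e^{2i\theta}\partial\lambda-\overline{\partial\lambda}\big)
\]
is not identically zero on $\mathcal O$. Fix such a $\theta$, and choose $\psi\in C_c^\infty(\mathcal O)$ with $\Re\int\psi\zeta<0$. We extend $\psi$ to be $3\Lambda$-periodic.

Near $\mathcal O$ we have $M_U(z)=M(z,\bar z)$, with $M$ holomorphic in two variables. For $\alpha=|\alpha|e^{i\theta}$ and small real $\tau$, put
\[
A_\tau:=\tfrac{i\alpha}2M(z,\bar z+\tau\psi)(1+\tau\dbar\psi),\qquad
Y_\tau:=\tfrac{i\alpha}2M(z,\bar z+\tau\psi)\,\psi .
\]
Then $\partial_\tau A_\tau=\dbar Y_\tau$ and $[A_\tau,Y_\tau]=0$. Suppose that $v(\alpha U)\ne0$, and solve $\partial_\tau\Psi_\tau=-Y_\tau\Psi_\tau$ with $\Psi_0=\Psi(\alpha U)$. The function $\dbar\Psi_\tau+A_\tau\Psi_\tau$ satisfies the same differential equation in $\tau$ and vanishes at $\tau=0$. So $\Psi_\tau$ is a frame for $A_\tau$.

The matrix $J_\tau=(\partial\Psi_\tau)\Psi_\tau^{-1}$ satisfies $\dbar J_\tau+[A_\tau,J_\tau]=-\partial A_\tau$. Lemma \ref{l:dS} and an integration by parts give
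\[
\frac d{d\tau}S(A_\tau)=2\Re\int\tr\big(J_\tau(\dbar Y_\tau+[A_\tau,Y_\tau])\big)=2\Re\int\tr(Y_\tau\,\partial A_\tau).
\]
The frame has disappeared from the right-hand side. Since $\tr(M_U\partial M_U)=\partial V=2\lambda\partial\lambda$, we get
\[
S(A_\tau)=S(A_0)-\tau\Re\Big(\alpha^2\int\psi\lambda\,\partial\lambda\Big)+\mathcal O(\tau^2|\alpha|^2).
\]
On the other hand, Lemma \ref{l:two} applies to $A_\tau$. On $\mathcal O$, the product of the two entries $b_1,b_2$ is $(\lambda+\tau\dbar(\lambda\psi)+\mathcal O(\tau^2))^2$. Therefore
\[
S(A_\tau)\le|\alpha|^2\Big(\frac12\int|V|-\tau\Re\int\psi\lambda\,\overline{\partial\lambda}+\mathcal O(\tau^2)\Big)+C|\alpha| .
\]
Together with \eqref{eq:DS}, the last two formulas show that
\[
2\pi\log|\mathcal D(\alpha)|\le|\alpha|^2\Big(\frac12\int|V|+\tau\Re\int\psi\zeta+\mathcal O(\tau^2)\Big)+C|\alpha| .
\]
By continuity this holds on the whole ray $\arg\alpha=\theta$, $|\alpha|\ge2$. Taking $\tau>0$ small, we conclude that
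\[
\limsup_{R\to\infty}R^{-2}\log|\mathcal D(Re^{i\theta})|<\frac1{4\pi}\int|V|
\]
for almost every $\theta$. The upper bound in \eqref{eq:two} allows us to apply Fatou's lemma in \eqref{eq:jensen}, and \eqref{eq:strict} follows.
\end{proof}

\subsection{A potential without magic angles}

\begin{proof}[Proof of Theorem \ref{t:none}]
Put $G(z):=-F(-z)/F(z)$. This meromorphic function has character $\chi$ and satisfies
\[
G(0)=1,\qquad G(\omega z)=G(z),\qquad G(\bar z)=\overline{G(z)},\qquad G(-z)=1/G(z).
\]
Define
\[
B:=\frac{G\,(G+\bar G^2)}{(1+|G|^2)^2},\qquad U:=\dbar B .
\]
Replacing $G$ by $1/G$ shows that
\begin{equation}\label{eq:B}
B(-z)=\frac{G+\bar G^2}{(1+|G|^2)^2}=\frac{B(z)}{G(z)} .
\end{equation}
In particular $B$ is real analytic everywhere, including at the poles of $G$. It has character $\bar\chi$, and $B(\omega z)=B(z)$ and $B(\bar z)=\overline{B(z)}$. Hence $U$ is real analytic and satisfies \eqref{eq:sym}. Moreover $U\not\equiv0$, because $B(0)\ne0$ and $\dbar$ is injective on functions with character $\bar\chi$.

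By \eqref{eq:B},
\[
M_U=\dbar Z,\qquad Z(z):=\begin{pmatrix}0&B(z)\\-B(-z)&0\end{pmatrix}=B(-z)\begin{pmatrix}0&G(z)\\-1&0\end{pmatrix}.
\]
Since $G$ is meromorphic, $Z$ commutes with $\dbar Z$ away from the poles of $G$, and hence everywhere. It follows that
\[
D(\alpha)=e^{-i\alpha Z/2}\,2D_{\bar z}\,e^{i\alpha Z/2},\qquad\alpha\in\CC .
\]
Multiplication by $e^{\pm i\alpha Z/2}$ preserves $\mathscr H$, where $2D_{\bar z}$ is invertible. So $D(\alpha)$ is invertible on $\mathscr H$ for every $\alpha\in\CC$, and $\mathcal A=\emptyset$.
\end{proof}

\end{document}
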